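\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Rate of convergence for grid peeling]{The optimal rate of convergence, up to logarithms, for grid peeling in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Grid peeling repeatedly deletes the vertices of the convex hull of a set of lattice points. We prove that, in every planar convex body of diameter at most $n$, the step at which a lattice point is deleted differs by $O(n\log^3 n)$ from the time at which the suitably normalized affine curve-shortening flow reaches it. The main term has order up to $n^{4/3}$, the constant is absolute, and no regularity of the boundary is required. The bound is optimal up to logarithms, also at points deep inside the body.
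\end{abstract}

\maketitle

\section{Introduction}

We study, for a large convex body $K\subset\R^2$, the discrete evolution
\begin{equation}\label{eq:peel}
S_0=K\cap\Z^2,\qquad S_{k+1}=\cP S_k:=S_k\setminus\{\text{vertices of }\conv S_k\},
\end{equation}
known as \emph{grid peeling}. The \emph{depth} of a point $z$ in a finite set $S$ and the \emph{layer number} of $S$ are
\[
d_S(z)=\min\{k:\ z\notin\cP^kS\},\qquad \cN(S)=\min\{k:\ \cP^kS=\emptyset\}.
\]
The evolution \eqref{eq:peel} has two scales. The overall shape of $\conv S_k$ changes slowly, whereas its edges change at every step and range over an unbounded set of lattice vectors.

Har-Peled and Lidick\'y \cite{HL} proved that the $n\times n$ grid has $\Theta(n^{4/3})$ layers. The order of magnitude in higher dimensions was recently found by Yan \cite{Yan}. Eppstein, Har-Peled and Nivasch \cite{EHN} conjectured that, after rescaling, \eqref{eq:peel} converges to the affine curve-shortening flow, and they asked for rigorous bounds on the accuracy of this approximation \cite[Conjecture 1 and Section 1.1]{EHN}. For bounded regions they obtained the layer number up to a constant factor. For random points in place of the grid, convergence was proved by Calder and Smart \cite{CS}.

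The closest work to ours is that of Rote, R\"uber and Saghafian \cite{RRS}. They found exact solutions of \eqref{eq:peel}, the \emph{grid parabolas}, and deduced the conjecture for parabolas with an axis of rational direction, with an error $O(n^{-1/3}\log n)$ on the grid of mesh $1/n$. Their result identifies the \emph{effective problem}: if one unit of time stands for one peeling step, the boundary should move inwards with
\begin{equation}\label{eq:flow}
\text{normal speed}=\Big(\frac{a\kappa}{3}\Big)^{1/3},\qquad a:=\frac{\zeta(3)}{\zeta(2)}=0.7307\ldots,
\end{equation}
where $\kappa$ is the curvature. This is the usual flow slowed down by the factor $c_g=(3/a)^{1/3}=1.6012\ldots$. A parabola only translates under \eqref{eq:flow}, so it can be trapped between two exact solutions for all times. A closed curve changes its shape, and to our knowledge no error estimate has been published for any closed curve.

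Our purpose is to determine the size of the error for arbitrary convex bodies. Let $u_K(z)$ be the time at which the flow \eqref{eq:flow} starting from $\partial K$ reaches $z$, and let $T_K$ be its extinction time. Our main result, Theorem \ref{thm:main}, gives an absolute constant $C$ such that, if $\diam K\le n$, $n\geq2$ and $S=K\cap\Z^2$, then
\[
\max_{z\in S}|d_S(z)-u_K(z)|\le Cn\log^3n,\qquad |\cN(S)-T_K|\le Cn\log^3n .
\]
For a fixed body and a grid of mesh $1/n$, it follows that the layers are within Hausdorff distance $O(n^{-1/3}\log^3n)$ of the flow (Corollary \ref{cor:haus}). This is a quantitative form of the conjecture of \cite{EHN} for all bounded regions. As an illustration, a disc of radius $r$ has
\[
\frac34\Big(\frac{\pi^2}{2\zeta(3)}\Big)^{1/3}r^{4/3}+O(r\log^3r)
\]
layers. The error in Theorem \ref{thm:main} cannot be $o(n)$, as the middle of a side of a square shows. This is not only a boundary effect: Theorem \ref{thm:lower} exhibits an error $n^{1-o(1)}$ at points of depth $n^{4/3-o(1)}$. We do not claim that the power of the logarithm is optimal.

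Two intermediate results may be of use elsewhere: $(i)$ travelling waves for \eqref{eq:peel} in every direction, described by the order statistics of the lattice points of a strip (Lemma \ref{lem:wave}); $(ii)$ a transport of the arithmetic measure $\sum_w\delta_w/\gcd(w)$ to a multiple of Lebesgue measure with polylogarithmic displacement (Theorem \ref{thm:cells}).

The scheme of the proof is taken from the work of Ghilli and Marchi \cite{GM} on singular perturbations of Hamilton--Jacobi equations, which builds on the perturbed test function method of Evans \cite{Ev} and on \cite{CDI}. They obtain a rate with an unbounded fast variable from a corrector that grows only logarithmically in the fast variable and depends continuously on the slow one. The corrector is inserted near a contact point, and a quadratic penalization keeps the new contact point nearby. Here the fast variable is the edge vector $w\in\Z^2$. The transport in $(ii)$ yields a corrector with both properties, see \eqref{eq:chi}, and a curvature bound confines $w$ to a ball, as the Lyapunov function does in \cite{GM}. The waves in $(i)$ generalize the grid parabolas of \cite{RRS}, from which we take the edge multiplicities. The link between bounded flows and bounded displacement used in $(ii)$ is due to Laczkovich \cite{La} and to Sodin and Tsirelson \cite{SoT}.

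Section \ref{sec:not} fixes the notation. In Section \ref{sec:gen} we treat the cell problem and the effective problem, and prove the rate. Section \ref{sec:part} deals with dilates of a fixed body and with the parabolic segments that give the lower bound. The appendices contain the construction of the transport and the estimates for the flow.

\section{Standing assumptions and notations}\label{sec:not}

A \emph{convex body} is a compact convex subset of $\R^2$ with nonempty interior. The letters $c,C$ and the symbol $O$ refer to absolute positive constants, unless otherwise stated. The support function of a compact set $X$ is $h_X(\nu)=\max_{x\in X}x\cdot\nu$; on the unit circle we regard it as a function of the angle $\theta$. Near the direction $(0,1)$ we use the chart
\[
x[p]:=px_1+x_2,\qquad H_X(p):=h_X(p,1)=\max_{x\in X}x[p],\qquad \pi(x):=-x_2/x_1 .
\]

We use the following known facts on the flow; see \cite{ST,A96,A00} and \cite[Section 8]{LT}.
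\begin{itemize}
\item[$(F1)$] Each convex body $K$ has an evolution $K(\tau)$, $0\le\tau\le T_K$, continuous in the Hausdorff distance, with $K(0)=K$ and $K(T_K)$ a point. For $0<\tau<T_K$ the boundaries are smooth, have positive curvature and solve \eqref{eq:flow}.
\item[$(F2)$] The evolution preserves inclusions, and $(FK)(|\det F|^{2/3}\tau)=F(K(\tau))$ for each affine bijection $F$. An ellipse $E$ centred at $0$ evolves by $E(\tau)=(1-\tau/T_E)^{3/4}E$, and a disc of radius $r$ has extinction time $\frac34c_gr^{4/3}$.
\end{itemize}
We set $u_K(z)=\max\{\tau:z\in K(\tau)\}$, $h(\cdot,\tau)=h_{K(\tau)}$ and $\Phi(\cdot,\tau)=H_{K(\tau)}$. Denote by $\omega=-h_\tau$ the normal speed and put $R=-1/\Phi_\tau$. Then \eqref{eq:flow} takes the two equivalent forms
\begin{equation}\label{eq:eff}
h_{\theta\theta}+h=\frac a3\,\omega^{-3},\qquad\qquad \Phi_{pp}=\frac a3R^3 .
\end{equation}

Since we shall rotate coordinates, $\Gamma$ denotes a rotated copy of $\Z^2$. For $w\in\Gamma\setminus\{0\}$, let $g(w)$ be the largest integer such that $w/g(w)\in\Gamma$; we call $w$ \emph{primitive} if $g(w)=1$. A finite set $S\subset\Gamma$ is \emph{lattice convex} if $S=\Gamma\cap\conv S$. The map $\cP$ preserves lattice convexity. It also preserves inclusions, because $\cP S=\{z\in S:z\in\conv(S\setminus\{z\})\}$.

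We treat upper and lower bounds together by means of a sign $\sigma=\pm1$. A sequence $(S_k)$ of finite subsets of $\Gamma$ is
\begin{itemize}
\item of \emph{type $+1$} if $S_{k+1}=\cP S_k$ for all $k$;
\item of \emph{type $-1$} if the $S_k$ are lattice convex and $\cP S_k\subset S_{k+1}\subset S_k$ for all $k$.
\end{itemize}
We write $H_k=H_{S_k}$.

\section{General convex bodies}\label{sec:gen}

\subsection{The cell problem}

The cell problem asks for a polygon which, under peeling, translates downwards with a prescribed speed $1/W$. We shall see that, up to a bounded oscillation, the second derivative of its support function is the measure
\begin{equation}\label{eq:mu}
\mu_W:=\sum_{\substack{w\in\Gamma\text{ primitive}\\ w_1>0}}\Big\lfloor\frac W{w_1}\Big\rfloor w_1\,\delta_{\pi(w)}
=\sum_{\substack{w\in\Gamma\\ 0<w_1\le W}}\frac{w_1}{g(w)}\,\delta_{\pi(w)} .
\end{equation}
The mean value of $1/g$ is $a$, so the mean density of $\mu_W$ is $aW^3/3$, in agreement with \eqref{eq:eff}. The next theorem is the quantitative form of this averaging. Its proof is given in Appendix \ref{app:cells}.

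\begin{theorem}\label{thm:cells}
For every $n\ge2$ there are a number $L$ with $1\le L\le C\log^2n$ and pairwise disjoint Borel sets $\cC_w$, covering $B(0,n)$, such that
\[
\cC_w\subset B(w,L),\qquad a\,|\cC_w|=\frac1{g(w)} .
\]
The index $w$ runs over a finite subset of $\Gamma\setminus\{0\}$ that contains all $w\in\Gamma$ with $0<|w|\le n$.
\end{theorem}

We now construct the travelling waves. Let $W$ be large and let
\[
\Sigma=\{x\in\Gamma:\ 0\le x_1<W,\ x_2\le0\}.
\]
For $|p|\le2$, let $\lambda_j(p)$ be the $j$-th largest of the numbers $x[p]$, $x\in\Sigma$, counted with multiplicity. The function $\lambda_j$ is continuous and piecewise affine, with pieces $x[\cdot]$, $x\in\Sigma$. We have $\lambda_{j+1}\le\lambda_j$, with strict inequality outside a countable set.

For $2W\le y\le10W$, the points of $\Sigma$ with $x[p]\ge-y$ are the lattice points of a trapezoid of area $Wy+pW^2/2$ and perimeter $O(W)$. Their number is $Wy+pW^2/2+O(W)$. Hence there are absolute constants $A_1,W_0\geq2$ such that
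\begin{equation}\label{eq:level}
\Big|\lambda_j(p)-\frac{pW}2+\frac jW\Big|\le A_1\quad\text{and}\quad\lambda_j(p)\le-2W
\end{equation}
whenever $W\ge W_0$, $4W^2\le j\le6W^2$ and $|p|\le2$.

Let $Z$ be a function on $[-2,2]$ with $Z''=\mu_W$ whose affine pieces have the form $x[\cdot]$ with $x\in\Gamma$. It is obtained by adding $\lfloor W/w_1\rfloor w$ to $x$ each time $p$ crosses $\pi(w)$, with $w$ primitive and $w_1>0$. We remain free to add $y[\cdot]$ to $Z$, for any $y\in\Gamma$. Set
\[
\psi_j=Z+\lambda_j .
\]

\begin{lemma}\label{lem:wave}
Let $W\ge W_0$, $4W^2\le j\le 6W^2-1$, let $J\subset[-2,2]$ be a compact interval, and let $(S_k)$ be of type $\sigma$. Assume that $\sigma(H_k-\psi_j)\le0$ on $J$ and that $\sigma(H_{k+1}-\psi_{j+1})\le0$ at the endpoints of $J$. Then $\sigma(H_{k+1}-\psi_{j+1})\le0$ on $J$.
\end{lemma}

\begin{proof}
\textbf{Case $\sigma=+1$.} Suppose that, for some $z\in S_{k+1}$, the function $z[\cdot]-\psi_{j+1}$ has a positive maximum on $J$. It is attained at an interior point $p_*$, and $z_1$ lies between the one-sided derivatives of $\psi_{j+1}$ at $p_*$. Let $x^-,x^+\in\Gamma$ give the pieces of $Z$ to the left and to the right of $p_*$. The slopes of $\lambda_{j+1}$ belong to $[0,W)$, so
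\[
x_1^-\le z_1<x_1^++W .
\]
Moreover $0\le x_1^+-x_1^-\le W$ by \eqref{eq:mu}. Hence, for at least one of the two signs, the lattice point $y=z-x^\pm$ satisfies $0\le y_1<W$. Since $z\in S_k$, we have
\[
\lambda_{j+1}(p_*)<y[p_*]\le\lambda_j(p_*)\le-2W .
\]
Thus $y_2\le0$, and $y\in\Sigma$. For $p$ near $p_*$ we still have $y[p]>\lambda_{j+1}(p)$, and therefore $y[p]\ge\lambda_j(p)$. On the side of $p_*$ where $Z=x^\pm[\cdot]$ this gives $z[p]\ge\psi_j(p)\ge H_k(p)$. So $z$ is a maximizer in $S_k$ for a whole interval of directions. It is then a vertex of $\conv S_k$, which contradicts $z\in\cP S_k$.

\textbf{Case $\sigma=-1$.} First, $\psi_{j+1}$ is convex. Indeed, two consecutive pieces of $\lambda_{j+1}$ come from points of $\Sigma$ that differ by $iw$, with $w$ primitive, $w_1>0$ and $|i|w_1<W$. They meet at $\pi(w)$, where the derivative of $\psi_{j+1}$ jumps by $(\lfloor W/w_1\rfloor+i)w_1\ge0$.

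Suppose that $\psi_{j+1}(p_*)>H_{k+1}(p_*)$ for some $p_*\in J$. Let $x\in\Gamma$ give a piece of $\psi_{j+1}$ at $p_*$, so that $x[\cdot]\le\psi_{j+1}$. The convex cone
\[
U=\{\nu\in\R^2:\ x\cdot\nu>h_{S_{k+1}}(\nu)\}
\]
contains $(p_*,1)$. It contains neither $0$ nor the vectors $(p,1)$ with $p\in\partial J$. Hence it consists of positive multiples of vectors $(p,1)$ with $p\in J$. For $p\in J$ we have
\begin{equation}\label{eq:chain}
x[p]\le\psi_{j+1}(p)\le\psi_j(p)\le H_k(p),
\end{equation}
while $x\cdot\nu\le h_{S_{k+1}}(\nu)\le h_{S_k}(\nu)$ for $\nu\notin U$. Therefore $x\in\Gamma\cap\conv S_k=S_k$. As $x\notin S_{k+1}$, it is a vertex of $\conv S_k$, and so it is the unique maximizer in $S_k$ for an open set of directions. These directions belong to $U$. Thus equality holds throughout \eqref{eq:chain} on a subinterval of $J$. This is impossible, because $\lambda_{j+1}<\lambda_j$ outside a countable set.
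\end{proof}

We shall use the waves in the following form.

\begin{prop}\label{prop:micro}
There is an absolute constant $A$ with the following property. Let $W\ge W_0$, $|p_1|\le1$, $J=[p_1-\frac1W,p_1+\frac1W]$ and $k_1\ge W^2$. Let $(S_k)$ be of type $\sigma$, and let $G\in C(J)$ satisfy
\begin{itemize}
\item[i)] $\sigma(G''-\mu_W)\le-AW^2$ in the interior of $J$, in the sense of distributions;
\item[ii)] $\sigma\big(H_{k_1-i}-G-i/W\big)\le-iA/W^2$ on $J$, for all integers $0\le i\le W^2$.
\end{itemize}
Then $\sigma(H_{k_1}-G)(p_1)<0$.
\end{prop}

\begin{proof}
By i), the function $\sigma(G-Z)+\frac A2W^2(p-p_1)^2$ is concave. Hence there is an affine function $\ell$ such that
\[
\sigma(G-Z-\ell)\le-\tfrac A2W^2(p-p_1)^2\quad\text{on }J,\qquad\text{with equality at }p_1 .
\]
Together with ii), this gives $\sigma(H_{k_1-i}-Z-\ell-i/W)\le-A/2$ on all of $J$ for $i=\lfloor W^2\rfloor$, and at the endpoints of $J$ for all $0\le i\le W^2$.

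Let $j_1=\lfloor6W^2\rfloor$. On $[-2,2]$, every affine function is within distance $3$ of some $y[\cdot]$ with $y\in\Gamma$. By \eqref{eq:level} we can therefore choose $y\in\Gamma$ so that the waves $\psi_j=Z+y[\cdot]+\lambda_j$ satisfy
\[
-2A_1-7\le\sigma\big(\psi_{j_1-i}-Z-\ell-i/W\big)\le-1\qquad\text{for }0\le i\le W^2 .
\]
Take $A=4A_1+14$. Applying Lemma \ref{lem:wave} $\lfloor W^2\rfloor$ times, we get $\sigma(H_{k_1}-\psi_{j_1})\le0$ on $J$. At $p_1$ this gives $\sigma(H_{k_1}-G)\le-1$.
\end{proof}

\subsection{Effective problem}

We need estimates for the flow that do not depend on the regularity of $\partial K$. Put
\[
m(\tau)=\min\{\tau,\,T_K-\tau\}.
\]
The following lemma is proved in Appendix \ref{app:est}.

\begin{lemma}\label{lem:est}
There is an absolute constant $c_0\in(0,\frac13)$ such that the following holds for every convex body $K$ with $\diam K\le n$.
\begin{itemize}
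\item[i)] For $0<\tau<T_K$ we have $c\sqrt{m(\tau)}/n\le\omega(\cdot,\tau)\le2n/m(\tau)$.
\item[ii)] Given $0<\tau_0<T_K$, set
\[
\Lambda=\frac{10n}{m(\tau_0)},\qquad R_0=R(0,\tau_0),\qquad\delta=\frac{c_0}{\Lambda R_0},\qquad\Theta=\frac{c_0R_0^2}{\Lambda^2}.
\]
Then $\Lambda R_0\ge1$, $R_0^2\le Cn\Lambda$ and $\Theta\le m(\tau_0)/2$. Moreover, for $|p|\le3\delta$ and $\tau_0-\Theta\le\tau\le\tau_0$,
\begin{equation}\label{eq:R}
R_0/2\le R\le2R_0,\qquad|R_p|\le4\Lambda R_0^2,\qquad|R_\tau|\le C\Lambda^2/R_0 .
\end{equation}
\end{itemize}
\end{lemma}

\subsection{Rate of convergence}

We come to the main result.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for every $n\ge2$ and every convex body $K\subset\R^2$ with $\diam K\le n$, the set $S=K\cap\Z^2$ satisfies
\[
|d_S(z)-u_K(z)|\le Cn\log^3n\quad\forall z\in S,\qquad\qquad|\cN(S)-T_K|\le Cn\log^3n .
\]
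\end{theorem}

We shall compare the peeling with the flow run on a slightly slower or faster clock. Let $L$ be given by Theorem \ref{thm:cells} and let
\[
b=C_*nL,
\]
where $C_*$ is a large absolute constant. If $\diam K\le n$ and $T_K>4b$, define
\begin{equation}\label{eq:clock}
s_0=2b,\qquad s_{k+1}=s_k+1-\sigma\frac{b}{m(s_k)},
\end{equation}
up to the last index $\bar k$ with $s_{\bar k}\le T_K-2b$. The increments lie in $[\frac12,\frac32]$. Since $T_K\le Cn^{4/3}$, we have $\sum_k1/m(s_k)\le C\log n$, and so
\begin{equation}\label{eq:drift}
|s_k-k|\le Cb\log n\qquad\text{for }0\le k\le\bar k .
\end{equation}
The theorem rests on the next proposition, which we prove at the end of the section.

\begin{prop}\label{prop:comp}
Let $C_*$ be a sufficiently large absolute constant and let $n$ be sufficiently large. Assume $\diam K\le n$ and $T_K>4b$, and let $(S_k)$ be of type $\sigma$. If the inequality
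\begin{equation}\label{eq:order}
\sigma\big(h_{S_k}-h(\cdot,s_k)\big)\le0
\end{equation}
holds for all $k\le\bar k$ with $s_k\le4b$, then it holds for all $k\le\bar k$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Replacing $n$ by a large constant multiple of it, we may assume that $n$ is large and that $\diam K\le n/100$. All the auxiliary bodies below then have diameter at most $n$. Note that $b\log n\le Cn\log^3n$.

\textbf{Lower bounds.} We may assume $T_K>8b$. By Lemma \ref{lem:est} i),
\[
h(\cdot,0)-h(\cdot,b)\ge cb^{3/2}/n\ge2 .
\]
So every unit lattice square that meets $K(b)$ is contained in $K$, and $K(b)\subset\conv S$. Take $\sigma=-1$ and let $k'$ be the last index with $s_{k'}\le4b$; then $k'\le4b$. The sequence $S_k=\cP^{(k-k')_+}S$ is of type $-1$ and satisfies \eqref{eq:order} for $k\le k'$. By Proposition \ref{prop:comp}, $K(s_k)\subset\conv S_k$ for all $k\le\bar k$. In particular $S_{\bar k}\ne\emptyset$, and \eqref{eq:drift} gives $\cN(S)\ge T_K-Cb\log n$.

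Let $z\in S$ with $u_K(z)\ge2b$, and let $k\le\bar k$ be the last index with $s_k\le u_K(z)$. Then $z\in S_k$ and $s_k\ge u_K(z)-3b$. Hence $d_S(z)\ge k-k'\ge u_K(z)-Cb\log n$. If $u_K(z)<2b$, this lower bound for $d_S(z)$ is trivial.

\textbf{Upper bounds.} Let $K'$ be a convex body with $\diam K'\le n$ and $T_{K'}>4b$. Proposition \ref{prop:comp} with $\sigma=+1$, used at the first $k$ with $s_k>u_{K'}(z)$, and \eqref{eq:drift} give
\begin{equation}\label{eq:star}
z\in S'\subset K'(4b)\cap\Z^2,\ \ u_{K'}(z)\le T_{K'}-3b\quad\Longrightarrow\quad d_{S'}(z)\le u_{K'}(z)+Cb\log n .
\end{equation}

\emph{Case a: $T_K\le8b$.} By John's theorem, $K$ lies between an ellipse and its concentric double. Hence $K-K$ lies in an ellipse centred at $0$, of diameter at most $n/25$ and extinction time at most $4^{4/3}\cdot8b<60b$. For large $n$, the disc of diameter $n/25$ has extinction time larger than $60b$. So we can enlarge this ellipse to a centred ellipse $E$ with $T_E=60b$ and $\diam E\le n/25$.

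Given $z\in S$, choose $y$ with $z-y\in\partial E$ and let $K'=y+3E$. By $(F2)$,
\[
K\subset y+2E\subset K'(4b),\qquad u_{K'}(z)=T_{K'}-60b\le Cb .
\]
Thus \eqref{eq:star} gives $\cN(S)\le Cb\log n$.

\emph{Case b: $T_K>8b$.} Let $z\in S\setminus K(4b)$, let $x$ be the point of $K(4b)$ nearest to $z$, and let $K'=2K-x$. For each $y\in K$ we have $K+(y-x)\subset K'$, and therefore $y\in K'(4b)$. Since $\frac{x+z}2\notin K(4b)$, we also have
\[
u_{K'}(z)=2^{4/3}u_K\Big(\frac{x+z}2\Big)\le2^{4/3}\cdot4b\le T_{K'}-3b .
\]
By \eqref{eq:star}, $d_S(z)\le Cb\log n$. Hence $S'=\cP^{k''}S\subset K(4b)$ for some $k''\le Cb\log n$.

Now apply \eqref{eq:star} to $S'$ and $K$. We get $d_S(z)\le u_K(z)+Cb\log n$ for all $z\in S$ with $u_K(z)\le T_K-3b$. In particular, the points left after $T_K+Cb\log n$ steps lie in $K(T_K-3b)$. Case a, applied to this body, gives $\cN(S)\le T_K+Cb\log n$. This also gives the required bound for the points with $u_K(z)>T_K-3b$.
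\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:comp}]
We shall choose three large absolute constants $B_1$, $B_2$, $C_*$, in this order. The constants $c,C$ do not depend on them. Suppose that \eqref{eq:order} fails, and let $k_0$ be the first index at which it does. Then $\tau_0:=s_{k_0}>4b$.

\textbf{Step 1: freezing at the first crossing.} We claim that $\sigma(h_{S_{k_0}}-h(\cdot,\tau_0))\le2$ on the unit circle. By Lemma \ref{lem:est} i), $\omega\le1/C_*$ on $[s_0,s_{\bar k}]$. For $\sigma=+1$ the claim follows from $S_{k_0}\subset K(s_{k_0-1})$. For $\sigma=-1$, all the lattice points in the interior of $K(s_{k_0-1})$ belong to $S_{k_0}$. By \eqref{eq:eff} this body has radius of curvature at least $1$, so it contains a unit disc tangent at any given boundary point. Every open unit disc contains a lattice point, and the claim follows.

Rotate the coordinates so that \eqref{eq:order} fails in the direction $(0,1)$. Then
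\begin{equation}\label{eq:touch}
\sigma\big(H_k(p)-\Phi(p,s_k)\big)\le3\quad(|p|\le1,\ k\le k_0),\qquad\sigma\big(H_{k_0}(0)-\Phi(0,\tau_0)\big)>0 .
\end{equation}
In both cases the sets $S_k$, $k\le k_0$, are nonempty. Take $\Lambda,R_0,\delta,\Theta$ from Lemma \ref{lem:est} ii) and put
\[
\eps=L\Lambda\le5/C_*,\qquad\beta=B_2\eps .
\]
As $C_*$ is chosen last, we may assume that $\eps$ and $\beta$ are as small as we like. We shall often use the relations
\begin{equation}\label{eq:scales}
1/R_0\le\Lambda\le\eps,\qquad L=\eps\,\delta R_0/c_0,\qquad R_0\le C\sqrt n .
\end{equation}
From now on $k_0-\Theta/2\le k\le k_0$. Since $\Theta\le m(\tau_0)/2\le\tau_0-s_0$, these indices are nonnegative and $s_k\in[\tau_0-\Theta,\tau_0]$. In particular $m(s_k)\le2m(\tau_0)$, and \eqref{eq:clock} gives
\begin{equation}\label{eq:gap}
\sigma(s_{k+1}-s_k-1)\le-C_*\eps/20\qquad(k<k_0).
\end{equation}

\textbf{Step 2: the corrector.} Define
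\[
\cW=\{w\in\Gamma:\ 0<w_1\le4R_0,\ |w_2|\le2\delta w_1\},\qquad X=\bigcup_{w\in\cW}\cC_w .
\]
By \eqref{eq:scales}, all the points considered in this step lie in $B(0,n)$, so Theorem \ref{thm:cells} applies. Put $r_k(p)=(1+\sigma\beta)R(p,s_k)$ and
\begin{gather*}
D_k=X\setminus\big\{x:\ x_1>0,\ |\pi(x)|\le3\delta,\ x_1>r_k(\pi(x))\big\},\\
\chi_k(p)=\frac a2\sum_{w\in\cW}\int_{\cC_w\cap D_k}\big(|w[p]|-|x[p]|\big)\,dx\qquad(|p|\le\delta).
\end{gather*}
The integrand is bounded by $2L$ and does not depend on $k$. Since $L\le\delta R_0$, we have $|X|\le C\delta R_0^2\le CR_0/\Lambda$. In the coordinates $x=x_1(1,-p)$ the area element is $|x_1|\,dx_1dp$. So \eqref{eq:R} gives
\[
|D_k\triangle D_{k+1}|\le\frac12\int_{-3\delta}^{3\delta}|r_k^2-r_{k+1}^2|\,dp\le C\delta\Lambda^2\le C\Lambda/R_0 .
\]
We obtain the size of the corrector and its dependence on the slow variable:
\begin{equation}\label{eq:chi}
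|\chi_k|\le C\eps\frac{R_0}{\Lambda^2},\qquad\qquad|\chi_{k+1}-\chi_k|\le C\frac{\eps}{R_0}.
\end{equation}

The second derivative of $\frac12|x[\cdot]|$ is $|x_1|\delta_{\pi(x)}$. Hence, in $(-\delta,\delta)$,
\begin{equation}\label{eq:chi2}
\chi_k''=\sum_{w\in\cW}\alpha_k(w)\,w_1\delta_{\pi(w)}-\rho_k(p)\,dp,
\end{equation}
where
\[
\alpha_k(w)=a|\cC_w\cap D_k|\in\Big[0,\frac1{g(w)}\Big],\qquad\rho_k(p)=a\int_{\{t:\ t(1,-p)\in D_k\}}t^2\,dt .
\]
Let $|p|\le\delta$. If $3L/\delta\le t\le r_k(p)$, then $t(1,-p)$ lies in a cell whose index is in $\cW$, and so it belongs to $D_k$. If $t<-L$ or $t>r_k(p)$, it does not belong to $D_k$. Since $(L/\delta)^3\le C\eps R_0^3$, we get
\begin{equation}\label{eq:rho}
\rho_k(p)=\frac a3r_k(p)^3+O(\eps R_0^3).
\end{equation}

Next let $w\in\cW$ with $|\pi(w)|\le\delta$, and let $x\in\cC_w$. If $x_1<R_0/4$, then $x\in D_k$. Otherwise $|\pi(x)-\pi(w)|\le CL/R_0\le\delta$, and \eqref{eq:R} gives $|r_k(\pi(x))-r_k(\pi(w))|\le C\eps R_0$. Also $|x_1-w_1|\le L\le\eps R_0$. Consequently
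\begin{equation}\label{eq:alpha}
\alpha_k(w)=\begin{cases}1/g(w)&\text{if }w_1\le r_k(\pi(w))-C\eps R_0,\\ 0&\text{if }w_1\ge r_k(\pi(w))+C\eps R_0 .\end{cases}
\end{equation}

\textbf{Step 3: the perturbed test function.} Set
\[
G_k(p)=\Phi(p,s_k)+\chi_k(p)+\sigma B_1\eps\Big(R_0^3p^2+\frac{k_0-k}{R_0}\Big).
\]
Let $M$ be the maximum of $\sigma(H_k(p)-G_k(p))$ for $|p|\le\delta$ and $k_0-\Theta/2\le k\le k_0$, and let it be attained at $(p_1,k_1)$. If $|p|\ge\delta/2$ or $k_0-k\ge\Theta/4$, the penalization has size at least $cB_1\eps R_0/\Lambda^2$. Note that $\eps R_0/\Lambda^2\ge1$. Comparing with the value at $(0,k_0)$, and using \eqref{eq:touch} and \eqref{eq:chi}, we can fix $B_1$ so that
\[
|p_1|\le\delta/2,\qquad k_1\ge k_0-\Theta/4 .
\]

\textbf{Step 4: comparison with the waves.} Let
\[
R_1=R(p_1,s_{k_1}),\qquad W=(1+2\sigma\beta)R_1\in[R_0/4,3R_0],\qquad J=\Big[p_1-\frac1W,\,p_1+\frac1W\Big].
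\]
Since $\Lambda$ is small, we have $W\ge W_0$, $J\subset(-\delta,\delta)$ and $W^2\le\Theta/4$. By \eqref{eq:R},
\begin{equation}\label{eq:frozen}
R(p,\tau)=(1+O(\eps))R_1\qquad\text{for }p\in J,\quad s_{k_1-\lfloor W^2\rfloor}\le\tau\le s_{k_1}.
\end{equation}
We check the hypotheses of Proposition \ref{prop:micro} for $G=G_{k_1}+\sigma M$.

For large $B_2$, \eqref{eq:frozen} gives $\sigma(W-r_{k_1})\ge cB_2\eps R_0$ on $J$. Use \eqref{eq:alpha} for the vectors $w\in\cW$ with $\pi(w)\in J$. If $\sigma=+1$, then $\alpha_{k_1}(w)=0$ whenever $w_1>W$. If $\sigma=-1$, then $\alpha_{k_1}(w)=1/g(w)$ whenever $w_1\le W$. In both cases \eqref{eq:mu} gives
\[
\sigma\Big(\sum_{w\in\cW}\alpha_{k_1}(w)w_1\delta_{\pi(w)}-\mu_W\Big)\le0\qquad\text{on }J .
\]
By \eqref{eq:eff}, \eqref{eq:chi2} and \eqref{eq:rho}, it follows that
\[
\sigma(G''-\mu_W)\le\sigma\frac a3R^3\big(1-(1+\sigma\beta)^3\big)+(C+2B_1)\eps R_0^3\le(-cB_2+C+2B_1)\,\eps R_0^3 .
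\]
Since $W^2\le9\eps R_0^3$ by \eqref{eq:scales}, we can fix $B_2$ so that hypothesis i) holds.

For $p\in J$ and $k_1-W^2\le k<k_1$, \eqref{eq:frozen} gives
\[
\Phi(p,s_k)-\Phi(p,s_{k+1})=\frac{s_{k+1}-s_k+O(\eps)}{R_1},\qquad\text{while}\qquad\frac1W=\frac{1+O(\beta)}{R_1}.
\]
Using \eqref{eq:gap} and the second bound in \eqref{eq:chi}, we obtain
\[
\sigma\Big(G_k-G_{k+1}-\frac1W\Big)\le\frac{\eps}{R_0}\Big(-\frac{C_*}{40}+C(1+B_1+B_2)\Big)\le-\frac A{W^2}
\]
for large $C_*$, because $W^{-2}\le16\eps/R_0$. Summing over $k$, and recalling that $\sigma(H_k-G_k)\le M$, we get hypothesis ii).

Proposition \ref{prop:micro} now yields $\sigma(H_{k_1}-G_{k_1})(p_1)<M$. This contradicts the choice of $(p_1,k_1)$.
\end{proof}

\section{Particular cases}\label{sec:part}

\subsection{Dilates of a fixed body}

By $(F2)$ and Theorem \ref{thm:main}, every convex body $K$ satisfies
\[
\cN(nK\cap\Z^2)=T_K\,n^{4/3}+O_K(n\log^3n).
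\]
For the unit square this refines the theorem of \cite{HL}. For the shape of the layers we have the following statement, in the normalization of \cite{EHN}. Recall that $K(c_gt)$ is the evolution of $K$ at time $t$ with normal speed $\kappa^{1/3}$.

\begin{corollary}\label{cor:haus}
Let $K$ be a convex body and let $I\subset(0,T_K/c_g)$ be compact. For large $n$ and all $t\in I$, the Hausdorff distance between
\[
\conv\cP^{\lfloor c_gtn^{4/3}\rfloor}\big(K\cap\tfrac1n\Z^2\big)\qquad\text{and}\qquad K(c_gt)
\]
is at most $C(K,I)\,n^{-1/3}\log^3n$.
\end{corollary}

\begin{proof}
Here the constants depend on $K$ and $I$. Let $K_n=nK$, $k=\lfloor c_gtn^{4/3}\rfloor$ and $e=Cn\log^3n$. Theorem \ref{thm:main} gives
\[
K_n(k+e)\cap\Z^2\subset\cP^k(K_n\cap\Z^2)\subset K_n(k-e).
\]
By Lemma \ref{lem:est} i), the speed of $K_n(\tau)$ is $O(n^{-1/3})$ for $|\tau-k|\le e$. So the bodies $K_n(k\pm e)$ are at distance $O(n^{2/3}\log^3n)$ from each other. As in Step 1 above, $K_n(k+e)$ is within distance $2$ of the convex hull of its lattice points. It remains to divide by $n$.
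\end{proof}

\subsection{Parabolic segments and optimality}

If $K=[0,n]^2$, each side loses at most two points per step. Its middle point $z$ has $d_S(z)\ge n/2$ and $u_K(z)=0$. Likewise, $[0,n]\times[0,\frac12]$ has at least $n/2$ layers and extinction time $O(n^{2/3})$. So neither bound of Theorem \ref{thm:main} can be replaced by $o(n)$. The next result shows that the exponent does not improve if only deep points are considered.

\begin{theorem}\label{thm:lower}
For arbitrarily large $n$ there are a convex body $K$ with $\diam K\le n$ and a point $z\in S=K\cap\Z^2$ such that
\[
u_K(z)\ge\frac{n^{4/3}}{\log^5n},\qquad\qquad u_K(z)-d_S(z)\ge\frac{c\,n}{\log^3n}.
\]
\end{theorem}

\begin{proof}
Let $f(j)=\sum_{q\mid j}q\varphi(q)\le j^2$, where $\varphi$ is Euler's function, and let $N(x)=\sum_{j\le x}f(j)$. We use the following results of \cite[Theorem 2 and Section 3]{RRS}, where $N(t)$ is called $H_t$.
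\begin{itemize}
\item $\Delta(x):=N(x)-\frac a3x^3=O(x^2\log x)$ for $x\ge2$.
\item For each odd $t$ there is an infinite convex polygonal chain $P_t$, with vertices in a translate of $\Z^2$, at vertical distance $O(t^2\log t)$ from the parabola $y=x^2/(2N(t))$. Peeling the grid points on or above $P_t$ for $t$ steps translates this set upwards by one unit.
\end{itemize}

\textbf{Step 1: choice of $t$.} We claim that $\Delta(t)\ge t^2/5$ for infinitely many odd $t$. The identity
\[
\int_1^\infty\Delta(x)\,x^{-s-1}dx=\frac{\zeta(s)\zeta(s-2)}{s\,\zeta(s-1)}-\frac a{3(s-3)}
\]
holds for $s>3$, and hence for $s>2$ by analytic continuation. The right-hand side stays bounded as $s\downarrow2$. If the claim were false, then for all large odd $t$ we would have
\[
\int_t^{t+2}\Delta(x)\,dx=2\Delta(t)+f(t+1)-2at^2+O(t)\le-\frac{t^2}{20}.
\]
This gives $\int_t^{t+2}\Delta(x)x^{-s-1}dx\le-t^{1-s}/20+O(t^{-2}\log t)$ for $2<s<3$. The left-hand side of the identity would then tend to $-\infty$, a contradiction.

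Fix a large such $t$ and write $N=N(t)$, $\ell=\log t$. Then $c_gN^{1/3}\ge t+\frac14$. We work on the grid of $P_t$, which amounts to translating $K$. Let $\Pi=\{y\ge x^2/(2N)\}$, and let $z$ be a grid point with $|z_1|\le1$ whose height $Y$ above $\partial\Pi$ belongs to $[N\ell^2,N\ell^2+1]$. Comparison with a vertical integer translate of $P_t$ shows that, for every convex body $K$ with $z\in K\subset\Pi$,
\begin{equation}\label{eq:dup}
d_S(z)\le tY+O(t^3\ell).
\end{equation}

\textbf{Step 2: truncation of the parabola.} An affine map of determinant $N^{-2}$, whose inverse has Lipschitz constant $O(N)$, sends $\Pi$ to $\{y\ge x^2/2\}$ and $z$ to $(0,Y/N)$. In the new coordinates let
\[
K=\{x^2/2\le y\le3\ell^5\}.
\]
We measure time by $\vartheta=\tau/(c_gN^{4/3})$, so that the normal speed is $\kappa^{1/3}$. Let $F(p,\vartheta)$ be the maximum of $px-y$ on the evolving body. It solves $F_\vartheta=-F_{pp}^{-1/3}$.

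The body $K$ contains the ellipse $\{x^2\le2y-y^2/\ell^5\}$, together with its images under the maps $(x,y)\mapsto(x+p,\,y+px+p^2/2)$ for $|p|\le3\ell^2$. This ellipse has centre $(0,\ell^5)$ and extinction time $\frac34\ell^5$, and its lowest point rises by $\vartheta+O(\vartheta^2/\ell^5)$. Hence
\[
F(p,\vartheta)\ge\frac{p^2}2-\vartheta-\frac12\qquad\text{for }|p|\le3\ell^2,\ 0\le\vartheta\le2\ell^2 .
\]
Let $E=e^{\vartheta-3\ell^2}\cosh p$ and $\Psi=p^2/2-\vartheta-E$. In the region $\{0\le\vartheta\le2\ell^2,\ E\le\frac12\}$ we have $|p|\le3\ell^2$ and
\[
\Psi_\vartheta=-1-E<-(1-E)^{-1/3}=-\Psi_{pp}^{-1/3}.
\]
Moreover $\Psi\le F$ on the parabolic boundary of this region. By the maximum principle, $F(0,\vartheta)\ge-\vartheta-e^{-\ell^2}$ for $\vartheta\le2\ell^2$. By symmetry and convexity, the evolving body then contains the segment from $(0,\vartheta+e^{-\ell^2})$ to $(0,\ell^5)$. In the original variables this gives
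\[
u_K(z)\ge c_gN^{4/3}\big(Y/N-e^{-\ell^2}\big)\ge tY+Y/4-1 .
\]
Together with \eqref{eq:dup}, we get $u_K(z)-d_S(z)\ge ct^3\ell^2$ and $u_K(z)\ge ct^4\ell^2$. Since $\diam K\le Ct^3\ell^5=:n$, the theorem follows.
\end{proof}

The bodies in Theorem \ref{thm:lower} depend on $n$. We do not know the exact order of the error for the dilates of a single body, such as the disc.

\appendix

\section{Proof of Theorem \ref{thm:cells}}\label{app:cells}

\begin{proof}
We may take $\Gamma=\Z^2$. Let $N$ be an integer comparable to a large constant multiple of $n$. For a function $f$ on $\{1,\dots,N\}^2$, let $\|f\|$ be the least $M$ such that
\[
f(x,y)=\phi(x,y)-\phi(x-1,y)+\psi(x,y)-\psi(x,y-1)\qquad\text{with }|\phi|,|\psi|\le M .
\]
This is a norm.

\textbf{Claim 1:} $\|1/g-a\|\le C\log^2N$.

For an integer $q\ge2$ define
\[
P_qf(x,y)=\mathbf 1_{q\mid x}\mathbf 1_{q\mid y}\,f(x/q,y/q),\qquad E_qf(x,y)=q^{-2}f(\lceil x/q\rceil,\lceil y/q\rceil).
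\]
If $(\phi,\psi)$ represents $f$, interpolate $\phi$ linearly in $x$ and $\psi$ linearly in $y$. Then the functions $q^{-1}\phi(x/q,\lceil y/q\rceil)$ and $q^{-1}\psi(\lceil x/q\rceil,y/q)$ represent $E_qf$. Thus
\begin{equation}\label{eq:Eq}
\|E_qf\|\le\|f\|/q .
\end{equation}
Put $F=q^2E_qf$ and let $\{\cdot\}$ denote the fractional part. A direct check shows that $P_qf-E_qf$ is represented by
\begin{equation}\label{eq:PE}
\phi=-F\,\{x/q\}\,\mathbf 1_{q\mid y},\qquad\psi=-F\,\{y/q\}/q ,
\end{equation}
where $\phi(0,y)=\psi(x,0)=0$.

Below, $p$ and $r$ denote primes. Let $1/f_p(w)$ be the largest divisor of $g(w)$ whose prime factors are all smaller than $p$. Set
\[
a_p=\prod_{r<p}\frac{1-r^{-2}}{1-r^{-3}},\qquad\gamma_{r,j}=r^{1-j}-r^{-j}\quad(j\ge1).
\]
Note that $\sum_{j\le v}\gamma_{r,j}=1-r^{-v}$, that $1-\sum_j\gamma_{r,j}r^{-2j}=(1-r^{-2})/(1-r^{-3})$, and that $f_r(r^jw)=f_r(w)$. Telescoping over the primes, we find
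\[
f_p=1-\sum_{r<p}\sum_{j\ge1}\gamma_{r,j}P_{r^j}f_r,\qquad a_p=1-\sum_{r<p}\sum_{j\ge1}\gamma_{r,j}E_{r^j}a_r .
\]
Therefore
\[
a_p-f_p=\sum_{r<p}\sum_j\gamma_{r,j}(P_{r^j}-E_{r^j})f_r+\sum_{r<p}\sum_j\gamma_{r,j}E_{r^j}(f_r-a_r).
\]
Let $p_N$ be the first prime larger than $N$, and let $p\le p_N$. We have $0\le f_r\le1$. By \eqref{eq:PE}, the first double sum is represented by a pair satisfying
\[
|\phi(x,y)|\le\#\{r:\ r\mid y\}\le\log_2N,\qquad|\psi|\le\sum_{r\le N}\frac1r\le\log N .
\]
Using \eqref{eq:Eq} for the second double sum, we get
\[
\|f_p-a_p\|\le C\log N+\sum_{r<p}\frac{\|f_r-a_r\|}r .
\]
By induction and Mertens' theorem, $\|f_p-a_p\|\le C\log N\prod_{r<p}(1+1/r)\le C\log^2N$. Finally, $f_{p_N}=1/g$ on the box, $|a_{p_N}-a|\le C/N$ and $\|1\|\le N$. This proves Claim~1.

A \emph{flow} is an antisymmetric function $j(w,w')$ on the pairs of neighbouring points of $\Z^2$, and its divergence at $w$ is $\sum_{w'}j(w,w')$. We set $1/g(0):=0$.

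\textbf{Claim 2:} there is a flow with $|j|\le M:=C\log^2N$ whose divergence is $1/g-a$ on $[-N,N]^2$.

Reflect the pair given by Claim 1 into the four quadrants, and extend it by zero to the remaining edges. The resulting flow has the required divergence at the points of the box off the axes. At each point of the box on an axis, the defect is $O(\log^2N)$. We remove it by adding a constant flow along a half-line issuing from that point and perpendicular to that axis (to either axis, for the origin). No edge belongs to two of these half-lines, and Claim 2 follows.

To conclude, let $\ell=\lceil4M/a\rceil$. Partition the plane into squares $Q$ of side $\ell$, each a union of unit squares centred at lattice points. The net flow $j(Q,Q')$ from $Q$ to a square $Q'$ sharing a side with it satisfies $|j(Q,Q')|\le M\ell$. Whenever $j(Q,Q')>0$, we let $Q$ take from $Q'$ a Borel subset of area $j(Q,Q')/a$. These subsets can be chosen disjoint, since $4M\ell/a\le\ell^2$.

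We obtain a new partition of the plane into sets $Q^*$, each contained in the union of $Q$ and its four neighbours. If $Q\subset[-N,N]^2$, then Claim 2 gives
\[
a|Q^*|=a\ell^2+\sum_{Q'}j(Q,Q')=\sum_{w\in Q\cap\Z^2}\frac1{g(w)} .
\]
We split such a $Q^*$ into Borel sets $\cC_w$ of area $1/(a\,g(w))$, one for each nonzero lattice point $w$ of $Q$. The statement holds with $L=3\ell$, because $N\ge n+2L$.
\end{proof}

\section{Estimates for the flow}\label{app:est}

\begin{proof}[Proof of Lemma \ref{lem:est}]
We start from the Harnack inequality of Chow \cite{Ch}, whose proof in our case is short. Differentiating \eqref{eq:eff} in time gives $a\omega_\tau=\omega^4(\omega_{\theta\theta}+\omega)$. Hence $q=\omega_\tau/\omega$ solves
\[
q_\tau=\frac1a\big(\omega^4q_{\theta\theta}+2\omega^3\omega_\theta q_\theta\big)+4q^2 ,
\]
and the maximum principle gives $q\ge-1/(4\tau)$.

In particular $\tau^{1/4}\omega$ is nondecreasing. Writing $m=m(\tau)$, we get
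\[
n\ge\int_\tau^{\tau+m}\omega(\theta,s)\,ds\ge2^{-1/4}m\,\omega(\theta,\tau),
\]
which is the upper bound in i).

By \eqref{eq:eff}, the Harnack inequality also says that $f=\omega+\frac3{4\tau}h$ satisfies $f_{\theta\theta}+f\ge0$, so $f$ is a support function. Place the origin in $K(\tau)$, which does not change $\omega$. Then $0\le h\le n$. The derivative of a nonnegative support function is bounded by its maximum. Therefore $|\omega_\theta|\le\max f+\frac{3n}{4\tau}\le\frac{7n}{2m}$. The function $V=1/R$ is the restriction of the one-homogeneous extension of $\omega$ to the line $\{(p,1)\}$, and so
\[
|V_p|\le(\omega^2+\omega_\theta^2)^{1/2}\le5n/m .
\]

Now fix $\tau_0$. We have shown that $1/R_0\le\Lambda$, and that $|V_p|\le\Lambda$ for $\tau_0-m(\tau_0)/2\le\tau\le\tau_0$. In particular $R(p,\tau_0)\ge R_0/2$ for $|p|\le1/(\Lambda R_0)$. Since $\Phi_p$ is the abscissa of a point of $K$, we obtain
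\[
n\ge\int\Phi_{pp}(p,\tau_0)\,dp\ge cR_0^2/\Lambda .
\]
This proves $R_0^2\le Cn\Lambda$. As the direction $(0,1)$ is arbitrary, it also proves the lower bound in i). It gives moreover $(R_0/\Lambda)^2\le Cm(\tau_0)$.

Consequently, the rescaled function
\[
v(y,s)=R_0\,V\Big(\frac y{\Lambda R_0},\ \tau_0+\frac{R_0^2}{\Lambda^2}\,s\Big)
\]
is defined for $-c_1\le s\le0$, with $c_1$ absolute, and satisfies
\[
av_s=v^4v_{yy},\qquad|v_y|\le1,\qquad v(0,0)=1 .
\]
Let $\eta\ge0$ be a fixed smooth function of integral $1$ supported in $[-\frac1{20},\frac1{20}]$, and let $I(s)=\int\eta\,v^{-3}dy$. Then $I(0)^{-1/3}\in[0.95,1.05]$, and $I'=\frac3a\int\eta'v_y\,dy$ is bounded. So $I(s)^{-1/3}\in[0.9,1.1]$ for $-c_2\le s\le0$, with $c_2$ absolute. This number is a value of $v(\cdot,s)$ on $[-\frac1{20},\frac1{20}]$. Hence $\frac12\le v\le2$ on $[-\frac14,\frac14]\times[-c_2,0]$.

The equation for $v$ is uniformly parabolic on this rectangle. The interior H\"older and Schauder estimates (see \cite{Li}) give $|v_s|\le C$ on $[-\frac18,\frac18]\times[-c_2/2,0]$. Scaling back and taking $c_0$ small, we obtain \eqref{eq:R} and $\Theta\le m(\tau_0)/2$.
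\end{proof}

\end{document}
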